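\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage[totalwidth=14cm,totalheight=21.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}
\newtheorem{de}[teo]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\pd}{\partial}
\newcommand{\pr}[1]{\langle #1\rangle}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2.}\ }

\title[Closed CMC hypersurfaces in Anti-de Sitter 4-manifolds]{Closed constant mean curvature hypersurfaces in Anti-de Sitter 4-manifolds}
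\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask which closed $3$-manifolds occur as the constant mean curvature slices of a globally hyperbolic Anti-de Sitter spacetime. The classical examples are hyperbolic or modelled on $\hyp^2\times\R$. We prove an Anti-de Sitter version of Andreev's theorem in which atoroidality is no longer required: every aspherical right-angled reflection $3$-orbifold occurs, except for the Euclidean cube. We also find obstructions that apply to all closed $3$-manifolds, and show that they are sharp for graph manifolds. Up to finite covers, this settles the question for all $3$-manifolds without hyperbolic pieces.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Historical background}
A maximal globally hyperbolic Anti-de Sitter spacetime with closed Cauchy hypersurfaces is foliated by hypersurfaces of constant mean curvature (CMC). This is a theorem of Andersson, Barbot, B\'eguin and Zeghib \cite{abbz}. Trebeschi \cite{tre} recovered it, without any compactness assumption, from his solution of the asymptotic Plateau problem in $\hyp^{n,1}$. These results leave open which closed manifolds the leaves can be. The corresponding question was answered by Barbot \cite{barflat} for flat spacetimes, and reduced to conformally flat geometry by Scannell \cite{sca} for de Sitter ones. For Anti-de Sitter spacetimes of dimension $2+1$ it is part of the classification of Mess \cite{mes}.

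In higher dimension, the basic examples are the \emph{split} spacetimes, whose Cauchy hypersurfaces are compact quotients of $\hyp^k\times\hyp^{n-k}$, $0\le k\le n$. Whether any other topology occurs was asked in \cite[Section~8]{bm} and \cite[Section~5]{open}. Lee and Marquis \cite{lm} found other examples for $4\le n\le8$, and Monclair, Schlenker and Tholozan \cite{mst} for all $n\ge4$. Their fundamental groups are Gromov hyperbolic, so by geometrization nothing new can be obtained in this way for $n=3$. In dimension $3+1$, we know of no earlier example whose Cauchy hypersurfaces are neither hyperbolic nor modelled on $\hyp^2\times\R$.

The question has gained weight from recent work on higher-dimensional Teichm\"uller theory \cite{bar,sst,bk} and on the curvature of maximal submanifolds \cite{mrt}, in which the closed manifold is given in advance. Its analogue in convex projective geometry was studied by Benoist \cite{ben} and by Ballas, Danciger and Lee \cite{bdl}.

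\subsection*{Main results}
We call a closed $n$-manifold a \emph{Cauchy manifold} if it is homeomorphic to a Cauchy hypersurface of a globally hyperbolic spacetime locally isometric to $\hyp^{n,1}$. By the results just quoted, the hypersurface can be taken to have any prescribed constant mean curvature.

A triangulation $L$ of $\sph^2$ is \emph{flag} if any set of pairwise adjacent vertices spans a simplex. Its right-angled Coxeter group $W_L$ is generated by one involution for each vertex, with adjacent involutions commuting. This is the orbifold fundamental group of the polytope dual to $L$, with mirrored faces and right dihedral angles. Andreev's theorem \cite{and} realizes this polytope in $\hyp^3$ exactly when $L$ has no chordless $4$-cycle, that is, when the orbifold is atoroidal. In Anti-de Sitter space this restriction disappears.

\begin{thmx}\label{teo:A}
Let $L$ be a flag triangulation of $\sph^2$ other than the octahedron. Then $W_L$ is isomorphic to a discrete subgroup of $\mathrm O(3,2)$, generated by reflections in timelike hyperplanes, which acts properly and cocompactly on an entire spacelike hypersurface of $\hyp^{3,1}$ with any prescribed constant mean curvature. Every closed manifold covering the associated orbifold is a Cauchy manifold.
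\end{thmx}

Both hypotheses are necessary. If $L$ is not flag the orbifold is not aspherical, and the octahedron is dual to the Euclidean cube; both cases are excluded by Theorem~\ref{teo:B} below. Theorem~\ref{teo:A} produces Cauchy manifolds whose JSJ decomposition has only hyperbolic pieces, only Seifert pieces, or pieces of both kinds. The truncated octahedron, for instance, gives manifolds of the first kind.

Next we turn to arbitrary closed orientable $3$-manifolds. An irreducible one which is not geometric has a finite cover in which every Seifert piece is a product $F\times\sph^1$, with $F$ orientable and $\chi(F)<0$ (see \cite{afw}). We then say that it \emph{has product pieces}. Such a piece $B$ is \emph{chargeless} if some homomorphism $\pi_1B\to\R$ is non-zero on the fibre of $B$ and vanishes, on each boundary torus shared with a Seifert piece, on the fibre of that piece. The \emph{Seifert graph} has a vertex for each Seifert piece and an edge for each JSJ torus with Seifert pieces on both sides.

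\begin{thmx}\label{teo:B}
Let $S$ be an orientable Cauchy $3$-manifold. Then $S$ is hyperbolic, or modelled on $\hyp^2\times\R$, or irreducible and not geometric. In the last case, if $S$ has product pieces, then its Seifert pieces are chargeless and its Seifert graph is bipartite.
\end{thmx}

For \emph{graph manifolds}, the irreducible non-geometric manifolds with only Seifert pieces, these are the only obstructions.

\begin{thmx}\label{teo:C}
A graph manifold with product pieces is a Cauchy manifold if and only if its pieces are chargeless and its Seifert graph is bipartite.
\end{thmx}

A general graph manifold is called chargeless if it has a finite cover with chargeless product pieces. By a theorem of Hagen and Przytycki \cite{hp}, these are exactly the virtually cocompactly cubulated graph manifolds.

\begin{corx}\label{cor:D}
A closed orientable $3$-manifold without hyperbolic pieces is finitely covered by a Cauchy manifold if and only if it is modelled on $\hyp^2\times\R$ or is a chargeless graph manifold.
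\end{corx}

By the theorem of Beyrer and Kassel \cite{bk}, each non-geometric example above lies in a connected component of the representation variety in $\mathrm{PO}(3,2)$ that consists entirely of discrete and faithful representations.

We do not obtain a classification of all Cauchy $3$-manifolds. For non-geometric manifolds with hyperbolic pieces that are not covered by Theorem~\ref{teo:A}, we only have the necessary conditions of Theorem~\ref{teo:B}.

\subsection*{Main ingredients}
The asymptotic Plateau problem is used in both directions. It turns an acausal orbit into an invariant complete hypersurface, on which cocompactness follows from homology. Conversely, on the maximal slice of a given spacetime it allows us to compare word length with matrix norms.

\smallskip\noindent\textit{Reflection groups.} Following Davis and Okun \cite{do}, we cut $L$ along chordless $4$-cycles. Each such cycle carries two real invariants, its \emph{widths}, and two pieces can be glued when their widths agree. The main point is that an atoroidal piece realizes \emph{every} pair of widths along a given cycle (Proposition~\ref{pro:prime}). For this we tilt the faces of a compact hyperbolic polyhedron into a second time direction. Tilting changes the dihedral angles, and we use the four colour theorem to keep them within the range of Andreev's theorem. Moving faces into an extra dimension is related to the local deformations of reflection groups studied by Kapovich \cite{kap}, and to the orthogonal ring patterns of \cite{bhr}.

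\smallskip\noindent\textit{Seifert pieces.} We show that the fibre of a Seifert piece acts as a boost of a Lorentzian plane, and that adjacent fibres have orthogonal planes. This gives both obstructions. Conversely, split spacetimes with totally geodesic boundary can be glued by exchanging fibre and base, as in the flip manifolds of Kapovich and Leeb \cite{kl}.

\subsection*{Organization of the paper}
Section~\ref{sec:ads} collects what we need about CMC hypersurfaces. Theorem~\ref{teo:B} is proved in Section~\ref{sec:obs}, and Theorem~\ref{teo:C} and Corollary~\ref{cor:D} in Section~\ref{sec:graph}. Section~\ref{sec:refl} reduces Theorem~\ref{teo:A} to a problem about configurations of vectors. We solve it for atoroidal pieces in Section~\ref{sec:prime} and in general in Section~\ref{sec:end}.

\section{Anti-de Sitter space}\label{sec:ads}

\subsection{Entire CMC hypersurfaces}
Let $\hyp^{n,1}=\{x\in\R^{n,2}:\pr{x,x}=-1\}$. Its time-orientation amounts to a continuous choice of orientation of the negative definite $2$-planes of $\R^{n,2}$. Its universal cover is conformal to $\sph^n_+\times\R$, where $\sph^n_+$ is an open hemisphere. If $(q,t)$ and $(q',t')$ project to $y$ and $y'$, and $\rho,\rho'$ are the distances of $q,q'$ from the pole, then
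\begin{equation}\label{eq:prod}
\pr{y,y'}+1=\frac{\cos d(q,q')-\cos(t-t')}{\cos\rho\,\cos\rho'}.
\end{equation}
Achronal subsets of the universal cover are graphs of $1$-Lipschitz functions. An \emph{admissible boundary} is the graph of a $1$-Lipschitz function $\sph^{n-1}\to\R$ with oscillation less than $\pi$. Its invisible domain is denoted by $\Omega(\Lambda)$. We use the following facts from \cite[Sections~1--3]{tre}.
\begin{enumerate}
\item Each point $p$ has a neighbourhood $\mathcal U_p$ that projects injectively to $\hyp^{n,1}$ and contains every achronal set through $p$.
\item Every achronal set has a largest extension to an entire achronal graph, which does not depend on the coordinates.
\item The boundary of an entire achronal graph is admissible, unless the graph is a degenerate totally geodesic hypersurface.
\item A properly embedded spacelike hypersurface $\Sigma$ is an entire acausal graph and a Cauchy hypersurface of $\Omega(\pd\Sigma)$.
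\end{enumerate}
We view such a $\Sigma$ inside $\hyp^{n,1}$, where distinct points of $\Sigma$ satisfy $\pr{x,y}<-1$.

\begin{teo}[{\cite[Theorems A and B]{tre}}]\label{teo:plateau}
For every admissible boundary $\Lambda$ and every $H\in\R$, there is exactly one properly embedded spacelike hypersurface $\Sigma_H$ with boundary $\Lambda$ and constant mean curvature $H$. Its induced metric is complete.
\end{teo}

A globally hyperbolic Anti-de Sitter spacetime with a closed Cauchy hypersurface $S$ extends to a quotient $\Omega(\Lambda)/\Gamma$. Here $\Gamma\cong\pi_1S$ is a discrete subgroup of $\mathrm O(n,2)$ preserving the time-orientation \cite{mes,abbz}. By uniqueness, $\Gamma$ preserves each $\Sigma_H$, and $\Sigma_H/\Gamma$ is homeomorphic to $S$. In particular, Cauchy manifolds are aspherical, and their finite covers are Cauchy manifolds.

\subsection{Group actions}
Variants of the next criterion appear in \cite{bar,lm,bk}.

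\begin{pro}\label{pro:crit}
Let $\Gamma<\mathrm O(n,2)$ be a discrete group that preserves the time-orientation and no isotropic line. Suppose that some $x\in\hyp^{n,1}$ satisfies $\pr{x,\gamma x}\le-1$ for all $\gamma\in\Gamma$. Then $\Gamma$ preserves an admissible boundary $\Lambda$, and acts properly on $\Omega(\Lambda)$ and on each $\Sigma_H$. If a finite-index subgroup $\Gamma_0$ is the fundamental group of a closed aspherical $n$-manifold, then $\Sigma_H/\Gamma_0$ is a closed Cauchy hypersurface of $\Omega(\Lambda)/\Gamma_0$.
\end{pro}
\begin{proof}
Choose coordinates in which a lift $\tilde x$ of $x$ is the pole at $t=0$. Each point of $\Gamma x$ has a unique lift with $|t|<\pi/2$, and by \eqref{eq:prod} these lifts form an achronal set $Y$. Given $\gamma\in\Gamma$, let $\tilde\gamma$ be its lift with $\tilde\gamma\tilde x\in Y$. The sets $Y$ and $\tilde\gamma Y$ lie in $\mathcal U_{\tilde\gamma\tilde x}$ and have the same projection, so they are equal. Thus $\Gamma$ lifts to a group preserving $Y$, and hence preserving its largest extension. That extension is not a degenerate totally geodesic hypersurface, because $\Gamma$ preserves no isotropic line. So its boundary $\Lambda$ is admissible.

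By Theorem~\ref{teo:plateau}, $\Gamma$ preserves $\Sigma_H$. Sending a point of $\Sigma_H$ to the plane spanned by it and its normal gives an equivariant map to the Riemannian symmetric space of $\mathrm O(n,2)$. Hence the action on $\Sigma_H$ is proper. The points of $\Sigma_H$ causally related to a compact subset of $\Omega(\Lambda)$ form a compact set, so the action on $\Omega(\Lambda)$ is proper too. Finally, $\Gamma_0$ is torsion-free and $\Sigma_H$ is contractible, so $\Sigma_H/\Gamma_0$ is an $n$-manifold with $H_n(\Sigma_H/\Gamma_0;\Z/2)=H_n(\Gamma_0;\Z/2)\ne0$. It is therefore closed.
\end{proof}

\begin{lem}\label{lem:growth}
The intrinsic distance of $\Sigma=\Sigma_H$ satisfies $\cosh d_\Sigma(x,y)\le-\pr{x,y}$. Consequently, if $\Gamma$ acts properly and cocompactly on $\Sigma$, there are $c,C>0$ such that
\begin{equation}\label{eq:qi}
c|\gamma|-C\le\log\|\gamma\|\le C|\gamma|\qquad\text{for all }\gamma\in\Gamma,
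\end{equation}
where $|\cdot|$ is a word length and $\|\cdot\|$ an operator norm.
\end{lem}
\begin{proof}
Let $u=-\pr{x,\cdot}$ on $\Sigma$, and let $N$ be the unit normal. Decomposing $x$ orthogonally gives $|\nabla u|^2=u^2-1+\pr{x,N}^2$. So $r=\operatorname{arccosh}u$ satisfies $|\nabla r|\ge1$ on $\Sigma\setminus\{x\}$. The integral curve of $-\nabla r/|\nabla r|^2$ starting at $y$ has speed at most $1$. By completeness it exists until time $r(y)$, when it reaches $x$. This proves the first claim. The second follows from $-\pr{x,\gamma x}\le C\|\gamma\|$ and the \v Svarc--Milnor lemma.
\end{proof}

\section{Obstructions}\label{sec:obs}

In this section $S=\Sigma/\Gamma$ is an orientable Cauchy $3$-manifold, with $\Sigma=\Sigma_0$. Let $\cone\subset\R^{3,2}$ be the closed convex cone spanned by $\Sigma$. It is $\Gamma$-invariant, and $\pr{y,z}\le0$ for all $y,z\in\cone$. Being spacelike, $\Sigma$ is not contained in $\nu^\perp$ for any isotropic $\nu\neq0$. In particular, $\cone$ contains no isotropic line.

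\subsection{Centralizers}
For $\gamma\in\Gamma$, let $X(\gamma)\in\mathfrak{so}(3,2)$ be the logarithm of the hyperbolic part of its Jordan decomposition. It commutes with the centralizer of $\gamma$, and $X$ is additive on commuting elements. Any commuting family of such logarithms lies in a conjugate of the $2$-dimensional space $\mathfrak a$, whose elements act with eigenvalues $\pm\lambda_1$ and $\pm\lambda_2$ on two fixed orthogonal Lorentzian planes. An element of $\mathfrak a$ is a \emph{boost} if exactly one $\lambda_i$ is non-zero. Two linearly independent boosts in $\mathfrak a$ have orthogonal planes.

\begin{lem}\label{lem:abelian}
Let $A\cong\Z^r$ be an undistorted subgroup of $\Gamma$. Then $X|_A$ is injective with discrete image. In particular, $r\le2$.
\end{lem}
\begin{proof}
The norm $\max(|\lambda_1|,|\lambda_2|)$ of $X(\gamma)$ equals $\lim_k\frac1k\log\|\gamma^k\|$. By \eqref{eq:qi}, it is bounded below by a positive multiple of the word length of $\gamma$ in $A$.
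\end{proof}

\begin{lem}\label{lem:boost}
Let $f\in\Gamma$ have $X(f)\ne0$, and suppose that its centralizer $Z$ in $\Gamma$ is not virtually solvable. Then $X(f)$ is a boost, and its plane $P_f$ contains a timelike vector of $\cone$.
\end{lem}
\begin{proof}
Let $E^+$ and $E^-$ be the eigenspaces of $X(f)$ for the largest and smallest eigenvalues. They are isotropic. Some $x\in\Sigma$ is not orthogonal to $E^-$, so it has a non-zero component in $E^+$. The vectors $f^kx/\|f^kx\|$ then accumulate in $E^+$. Hence $\cone\cap E^+\ne\{0\}$, and likewise $\cone\cap E^-\neq\{0\}$.

If $X(f)$ had five distinct eigenvalues, $Z$ would be abelian. Suppose that $|\lambda_1|=|\lambda_2|$. Then $E^+$ is a plane and $Z$ embeds in $\mathrm{GL}(E^+)\times\{\pm1\}$. It preserves $\cone\cap E^+$, which is a ray or a sector containing no line. So $Z$ is virtually triangular, a contradiction.

Therefore $X(f)$ is a boost, and $P_f=E^+\oplus E^-$. Choose non-zero $\nu^\pm\in\cone\cap E^\pm$. Their product is non-zero and non-positive, so $\nu^++\nu^-$ is timelike.
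\end{proof}

In the situation of Lemma~\ref{lem:boost}, the logarithm of the modulus of the eigenvalue on the line $E^+$ defines a homomorphism
\[\chi_f\colon Z\to\R,\qquad\chi_f(f)\ne0.\]

\subsection{Proof of Theorem~\ref{teo:B}}
Since $S$ is aspherical, it is irreducible by geometrization. In Steps 1 and 2 we pass freely to finite covers.

\step{1}{The geometries $\mathbb E^3$, $\mathrm{Nil}$ and $\widetilde{\mathrm{SL}}_2$}
Lemma~\ref{lem:abelian} excludes $\Gamma\cong\Z^3$. In the Nil case, a central element $z\neq1$ has $|z^k|$ comparable to $\sqrt k$. By \eqref{eq:qi}, $\|z^k\|$ then grows faster than any polynomial but more slowly than any exponential, which is impossible for the powers of a matrix. In the $\widetilde{\mathrm{SL}}_2$ case we may assume that $S$ is a circle bundle with non-zero Euler number. Its fibre $f$ is central and undistorted, so Lemmas~\ref{lem:abelian} and~\ref{lem:boost} give a homomorphism $\Gamma\to\R$ that is non-zero on $f$. But $f$ is torsion in $H_1(S)$.

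\step{2}{The geometry $\mathrm{Sol}$}
Suppose that $\Gamma=\Z^2\rtimes\langle g\rangle$, where $g$ acts with eigenvalues $\lambda^{\pm1}$, $\lambda>1$. Conjugation by $g$ permutes the finitely many characters of $\Z^2$ that occur as eigenvalues, so these characters have finite order. We may thus assume that $\Z^2$ is unipotent. Its logarithm is a lattice in a plane of commuting nilpotent elements, with a basis $X_\pm$ such that $gX_\pm g^{-1}=\lambda^{\pm1}X_\pm$.

We claim that $X_\pm^2\ne0$. Conjugating a lattice element by powers of $g$ gives lattice elements $sX_++\varepsilon X_-$ with $|s|\to\infty$ and $s\varepsilon$ constant. If $X_+^2=0$, then for $x\in\Sigma$
\[
\pr{x,\exp(sX_++\varepsilon X_-)x}=\pr{x,\exp(\varepsilon X_-)x}+s\pr{x,X_+\exp(\varepsilon X_-)x}.
\]
This stays bounded because $\pr{x,X_+x}=0$, contradicting Lemma~\ref{lem:growth}. The same argument applies to $X_-$.

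So $X_\pm$ has Jordan type $(3,1,1)$ or $(5)$. Its last non-zero power is symmetric of rank one, with image an isotropic line $\ell_\pm$. The eigenvalue of $g$ has modulus greater than $1$ on $\ell_+$ and less than $1$ on $\ell_-$, so these lines are distinct. Since $X_+$ and $X_-$ are nilpotent and commute, both vanish on $E=\ell_+\oplus\ell_-$. As $\ell_+\subset\operatorname{im}X_+=(\ker X_+)^\perp$, the plane $E$ is isotropic.

Write $E^\perp=E\oplus\R w$ with $\pr{w,w}=1$, and identify $\mathfrak{so}(3,2)$ with $\Lambda^2\R^{3,2}$. Then $X_\pm\equiv\nu_\pm\wedge w$ modulo $\Lambda^2E$, for some $\nu_\pm\in E$. We have $X_\pm^3=0$, and the image of $X_\pm^2$ is $\R\nu_\pm$. So $\nu_\pm$ spans $\ell_\pm$. But then $[X_+,X_-]=\pm\nu_+\wedge\nu_-\ne0$, a contradiction.

\step{3}{Charges}
Now let $S$ be non-geometric with product pieces. The fundamental groups of the JSJ tori are undistorted in $\Gamma$ by \cite[Theorem~1.1]{kl}. Let $f$ be the fibre of a Seifert piece $B$. Its centralizer contains $\pi_1B$, so $X(f)$ is a boost by Lemmas~\ref{lem:abelian} and~\ref{lem:boost}. Let $f'$ be the fibre of a Seifert piece adjacent to $B$ along a torus $T$. The elements $f,f'\in\pi_1T$ are independent, so $X(f)$ and $X(f')$ are independent commuting boosts. Hence $P_f\perp P_{f'}$, and $\chi_f(f')=0$. Thus $B$ is chargeless.

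\step{4}{Parity}
Consider a lift of $B$ to $\Sigma$, with fibre $f$, which has a Seifert neighbour with fibre $f'$. Choose timelike vectors $y\in\cone\cap P_f$ and $z\in\cone\cap P_f^\perp$. They exist by Lemma~\ref{lem:boost}, since $P_{f'}\subset P_f^\perp$. The subspaces $P_f$ and $P_f^\perp$ are Lorentzian and products in $\cone$ are non-positive, so $y$ and $z$ each range in a convex set. Therefore the orientation of the negative plane with basis $(y,z)$ does not depend on the choices. It is also invariant under $\Gamma$, so it assigns a sign to $B$. Taking $z\in P_{f'}$, we see that the sign of the neighbour is that of $(z,y)$. Adjacent Seifert pieces thus have opposite signs. \qed

\section{Graph manifolds}\label{sec:graph}

The map $(x,y,\theta)\mapsto(\cos\theta)x+(\sin\theta)y\in\R^{k,1}\oplus\R^{n-k,1}$ embeds $\hyp^k\times\hyp^{n-k}\times(0,\pi/2)$ as an open subset of $\hyp^{n,1}$, with metric
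\begin{equation}\label{eq:split}
-d\theta^2+\cos^2\theta\,g_{\hyp^k}+\sin^2\theta\,g_{\hyp^{n-k}}.
\end{equation}
The level sets of $\theta$ are the cylinders of \cite[Appendix~A]{tre}. In particular, closed manifolds modelled on $\hyp^2\times\R$ are Cauchy manifolds. Restricting either factor to a hyperplane gives a totally geodesic timelike hypersurface.

\begin{proof}[Proof of Theorem~\ref{teo:C}]
The conditions are necessary by Theorem~\ref{teo:B}. Assume that they hold. Colour the pieces black and white so that adjacent pieces have different colours. For each piece $B=F\times\sph^1$, fix a homomorphism $\chi_B\colon\pi_1B\to\R$ as in the definition of chargeless.

\step{1}{Geometry on the pieces}
Let $T$ be a boundary torus of $B$, with adjacent piece $B'$. The restriction of $\chi_{B'}$ to $\pi_1T$ is non-zero and vanishes on the fibre of $B$. So it descends to the fundamental group of the corresponding component of $\pd F$, and its absolute value on a generator is a positive number. Choose a hyperbolic metric on $F$ with geodesic boundary and with these numbers as boundary lengths.

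Let $\pi_1B$ act on $\widetilde F\times\R$ through $\pi_1F$ on the first factor, and by the translations $\chi_B$ on the second. This gives $B$ a metric locally of the form $g_F+ds^2$, with totally geodesic boundary. The torus $T$ becomes the quotient of $\R^2$ by $(\pm\chi_{B'},\chi_B)(\pi_1T)$, where the first coordinate is horizontal and the second vertical. Seen from $B'$, it is the quotient by $(\pm\chi_B,\chi_{B'})(\pi_1T)$. So the gluing map is isotopic to an isometry that exchanges the horizontal and vertical directions.

\step{2}{The spacetime}
Give $B\times(0,\pi/2)$ the metric
\[
-d\theta^2+\cos^2\theta\,g_F+\sin^2\theta\,ds^2\qquad\text{or}\qquad-d\theta^2+\sin^2\theta\,g_F+\cos^2\theta\,ds^2,
\]
according as $B$ is black or white. By \eqref{eq:split}, each piece is Anti-de Sitter with totally geodesic timelike boundary. By Step~1, the two metrics induced on $T\times(0,\pi/2)$ agree. Local isometries of $\hyp^{2,1}$ extend to $\hyp^{3,1}$ with either coorientation. The pieces therefore glue to a smooth Anti-de Sitter manifold homeomorphic to $S\times(0,\pi/2)$.

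The level sets of $\theta$ meet the boundaries orthogonally, so $\theta$ is a proper $C^1$ function with timelike gradient. Along a causal curve, the length for an auxiliary Riemannian metric is bounded on every compact range of $\theta$. So $\theta$ takes every value exactly once along each inextendible causal curve, and its level sets are Cauchy hypersurfaces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Suppose that a finite cover is a Cauchy manifold. By Theorem~\ref{teo:B}, the manifold is modelled on $\hyp^2\times\R$ or is a graph manifold. In the second case, apply Theorem~\ref{teo:B} to a further cover with product pieces. Conversely, take a cover with chargeless product pieces. If its Seifert graph is not bipartite, pass to the double cover induced by the bipartite double cover of that graph. Then apply Theorem~\ref{teo:C}.
\end{proof}

\begin{oss}
Step~2 works in every dimension. Let $M$ and $M'$ be compact hyperbolic manifolds of dimension at least $2$, with non-empty totally geodesic boundary. Put the metric \eqref{eq:split} on the products of $M\times\pd M'$ and of $\pd M\times M'$ with $(0,\pi/2)$. Gluing them shows that $\pd(M\times M')$ is a Cauchy manifold.
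\end{oss}

\section{Reflection groups}\label{sec:refl}

\begin{de}
A \emph{realization} of a finite graph assigns to each vertex $v$ a vector $e_v\in\R^{3,2}$ with $\pr{e_v,e_v}=1$, so that for $v\ne w$
\[
\pr{e_v,e_w}=0\ \text{ if $v,w$ are adjacent},\qquad\pr{e_v,e_w}<-1\ \text{ otherwise}.
\]
A \emph{square} is a $4$-cycle $(a,b,c,d)$ without chords. Its \emph{widths} in a realization are the numbers $-\pr{e_a,e_c}$ and $-\pr{e_b,e_d}$.
\end{de}

\subsection{From realizations to spacetimes}
\begin{pro}\label{pro:real}
If a flag triangulation $L$ of $\sph^2$ has a realization, then the conclusions of Theorem~\ref{teo:A} hold for $L$.
\end{pro}
\begin{proof}
The reflections $r_v(y)=y-2\pr{y,e_v}e_v$ preserve the time-orientation and define a representation of $W_L$.

Write the Gram matrix of the $e_v$ as $I-M$, where $M$ has non-negative entries. No vertex of $L$ is adjacent to all the others, so every irreducible block of $M$ has an entry greater than $1$. By the Perron--Frobenius theorem, there is a combination $x$ of the $e_v$ with positive coefficients such that $\pr{x,e_v}<0$ for all $v$. It is timelike, and we normalize it so that $x\in\hyp^{3,1}$. Set $\kappa=\min_v|\pr{x,e_v}|$.

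Let $w=r_{v_1}\cdots r_{v_k}$ be a reduced word. The roots $\beta_j=r_{v_1}\cdots r_{v_{j-1}}e_{v_j}$ are non-negative combinations of the $e_v$ \cite{vin71,kra}. Since $\pr{\beta_j,\beta_j}=1$ and the off-diagonal products are non-positive, the coefficients of $\beta_j$ sum to at least $1$. From $wx-x=-2\sum_j\pr{x,e_{v_j}}\beta_j$ we get
\[\pr{x,wx}\le-1-2\kappa^2k.\]
So the representation is faithful and discrete.

An invariant isotropic line would be orthogonal to every $e_v$, hence to $x$. But $x$ and the three vectors of a face of $L$ span a subspace of signature $(3,1)$, whose orthogonal complement is negative definite. So there is no such line.

A torsion-free finite-index subgroup $\Gamma_0<W_L$ is the fundamental group of a closed aspherical $3$-manifold covering the orbifold \cite{dav}. Proposition~\ref{pro:crit} now applies. The manifold $\Sigma_H/\Gamma_0$ is homeomorphic to that cover, since closed aspherical $3$-manifolds are determined by their fundamental groups \cite{afw}.
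\end{proof}

\subsection{Gluing along a square}
\begin{lem}\label{lem:glue}
Let a graph $G$ be the union of two induced subgraphs $G_1,G_2$ that intersect in a square $Q$. Suppose that each $G_i\setminus Q$ is connected, and that at least one of them has no vertex adjacent to all of $Q$. Given realizations of $G_1$ and $G_2$ with the same widths at $Q$, there is a realization of $G$ that restricts to each of them up to isometry.
\end{lem}
\begin{proof}
The vectors of $Q=(a,b,c,d)$ span the orthogonal sum $V$ of two Lorentzian planes, and their Gram matrix is determined by the widths. So we may assume that the two realizations agree on $Q$. The line $V^\perp$ is spanned by a unit spacelike vector $\nu$.

Let $K=\{x\in V:\pr{x,e_q}\le0\text{ for all }q\in Q\}$. In suitable coordinates on their plane, $e_a$ and $e_c$ are $(\pm\cosh u,\sinh u)$ with $u>0$. The two inequalities they impose then read $|x_1|\le x_2\tanh u$. The same holds for $e_b$ and $e_d$. Hence $\pr{x,y}\le0$ for all $x,y\in K$, and every non-zero vector of $K$ is timelike.

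For a vertex $v\notin Q$, write $e_v=x_v+\lambda_v\nu$ with $x_v\in K$. Then $\lambda_v^2=1-\pr{x_v,x_v}\ge1$, with equality only if $v$ is adjacent to all of $Q$. If $v,w\in G_i\setminus Q$ are adjacent, then $\lambda_v\lambda_w=-\pr{x_v,x_w}\ge0$. So the sign of $\lambda_v$ is constant on $G_i\setminus Q$. Reflecting one realization in $V$ if necessary, we make the two signs opposite. For $v\in G_1\setminus Q$ and $w\in G_2\setminus Q$ we then have $\pr{e_v,e_w}\le\lambda_v\lambda_w<-1$.
\end{proof}

\section{Prime triangulations}\label{sec:prime}

A flag triangulation of $\sph^2$ is \emph{prime} if it is not the suspension of a polygon and each of its squares is the link of a vertex. This section proves the following statement.

\begin{pro}\label{pro:prime}
Let $L$ be prime, let $(a,b,c,d)$ be the link of a vertex of degree $4$, and let $s,t>1$. Then $L$ has a realization with $-\pr{e_a,e_c}=s$ and $-\pr{e_b,e_d}=t$.
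\end{pro}

\subsection{Combinatorics}
In a flag triangulation of $\sph^2$, every link is a chordless cycle of length at least $4$. The next facts go back to \cite{do}.

\begin{lem}\label{lem:comb}
Let $L$ be prime.
\begin{enumerate}
\item No two vertices of degree $4$ are adjacent.
\item If $v$ has link $(a,b,c,d)$, the only common neighbours of $a$ and $c$ are $b$, $d$ and $v$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $v$ and $w$ have links $(a,w,c,b)$ and $(a,v,c,d)$. Then $b\ne d$ by flagness. If $b$ and $d$ are adjacent, $L$ is the octahedron. Otherwise $(a,b,c,d)$ is a square, hence the link of a further vertex, and $L$ is the suspension of a pentagon.

(2) Another common neighbour $y$ would give a square $(a,v,c,y)$. This would be the link of a vertex of degree $4$ adjacent to $v$, contradicting (1).
\end{proof}

Let $L^\circ$ be the graph obtained from $L$ by deleting the vertices of degree $4$. We call their links \emph{holes}. By Lemma~\ref{lem:comb}, two holes meet in at most a vertex or an edge. So adding one diagonal in each hole turns $L^\circ$ into a triangulation $T$ of $\sph^2$.

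If there are $h$ holes and $T$ has $p$ vertices, Euler's formula gives $2h+p\ge12$ for $L$ and $2h\le2p-4$ for $T$. Hence $p\ge6$. We also record two properties of $T$.
\begin{itemize}
\item[(T1)] A $3$-cycle that does not bound a face contains at least two diagonals. This follows from flagness and Lemma~\ref{lem:comb}(2).
\item[(T2)] A $4$-cycle without diagonals among its edges bounds the union of two faces. Indeed, it either has a chord in $L$ or is a hole.
\end{itemize}

\subsection{Hyperbolic polyhedra}
We use Andreev's theorem in the following form.

\begin{teo}[\cite{and,rhd}]\label{teo:andreev}
Let $T$ be a triangulation of $\sph^2$ with at least six vertices. Assign angles in $(0,\pi/2]$ to its edges so that their sum is
\begin{enumerate}
\item greater than $\pi$ around each face;
\item less than $\pi$ around each $3$-cycle that does not bound a face;
\item less than $2\pi$ around each $4$-cycle that does not bound the union of two faces.
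\end{enumerate}
Then there is a compact convex polyhedron in $\hyp^3$ dual to $T$ with these dihedral angles. It is unique up to isometry and depends continuously on the angles.
\end{teo}

Denote by $n_v\in\R^{3,1}$ the outward unit normals of such a polyhedron. If $vw$ is an edge of $T$, then $-\pr{n_v,n_w}$ is the cosine of its angle. Otherwise $\pr{n_v,n_w}<-1$, as in every compact polyhedron with non-obtuse angles \cite{vin85}.

\begin{lem}\label{lem:pinch}
Let $T$ be obtained from a prime $L$ as above, and let $(a,b,c,d)$ be a hole with diagonal $ac$. Consider a sequence of compact polyhedra $P_k$ dual to $T$, with non-obtuse angles. If the angles tend to $\pi/2$ on the edges of $L^\circ$ and to $0$ on the diagonals, then $\pr{n_b,n_d}\to-1$.
\end{lem}
\begin{proof}
It suffices to prove this along a subsequence. Put $\nu=n_a+n_c$, omitting the index $k$. Then $\pr{\nu,\nu}\to0$. By Lemma~\ref{lem:comb}(2),
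\begin{equation}\label{eq:far}
\limsup\,\pr{\nu,n_v}\le-1\qquad\text{for }v\notin\{a,b,c,d\}.
\end{equation}
The function $u=-\pr{\cdot,\nu}$ on $P_k$ is the sum of the non-negative functions $-\pr{\cdot,n_a}$ and $-\pr{\cdot,n_c}$. It vanishes on the edge $ac$.

\step{1}{Normalization}
Take $v\notin\{a,b,c,d\}$ and a point of the face $v$, and move that point to a fixed $o\in\hyp^3$ by an isometry. Suppose that $u(o)\to0$ along a subsequence. Then $n_a$, $n_c$ and $n_v$ are bounded. Any limit of $\nu$ is isotropic and orthogonal to $o$, hence zero. This contradicts \eqref{eq:far}.

So $u$ takes some fixed value $u_0>0$ on $P_k$ for all large $k$. We normalize instead so that $o\in P_k$ and $u(o)=u_0$. Along a subsequence, $n_a$ and $n_c$ converge, and $\nu$ tends to a non-zero future isotropic vector $\nu_\infty$.

\step{2}{The discs at infinity}
The discs $D_v=\{\xi\in\pd\hyp^3:\pr{\xi,n_v}\ge0\}$ cover $\pd\hyp^3$, because $P_k$ is compact. Seen from $o$, they are at most hemispheres. Along a subsequence, for each $v$ either $n_v$ converges or $D_v$ shrinks to a point. The limits of the discs of the first kind form a closed set with finite complement, so they still cover the sphere.

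The limits of $D_a$ and $D_c$ are tangent at $[\nu_\infty]$, and their complement approaches this point through two cusps. If the limit of another disc $D_v$ contains $[\nu_\infty]$, then $\pr{\nu_\infty,n_v}\ge0$. By \eqref{eq:far}, $v$ is $b$ or $d$. Its boundary circle then passes through $[\nu_\infty]$ orthogonally to the two tangent circles, so near that point it covers only one of the cusps. Therefore both $n_b$ and $n_d$ converge.

Their limits are unit vectors in the orthogonal complement of the limits of $n_a$ and $n_c$, which is a degenerate plane. So their product is $\pm1$. Since it is non-positive, it is $-1$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:prime}}
We realize $L^\circ$ first, and fill in the holes at the end.

\step{1}{Tilting angles}
Add a diagonal to each hole arbitrarily, and colour the resulting planar graph properly with colours $1,2,3,4$ \cite{rsst}. We may assume that $a$ has colour $1$ and $b$ has colour $2$. Every hole has at least three colours, so it has a vertex of colour $1$ or $2$.

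We keep the colouring and choose the diagonals anew. In the given hole we take $ac$. If a second hole contains the edge $ab$, we take its diagonal through $b$; this is disjoint from $ac$. In every other hole we take a diagonal with an endpoint of colour $1$ or $2$. Let $T$ be the resulting triangulation.

Let $(\alpha,\beta)$ range over a compact set $R\subset(0,\pi/2)^2$, to be fixed in Step~4. We shall take $\eta>0$ small in terms of $R$, and then $\varepsilon\in(0,\eta]$ small in terms of $R$ and $\eta$. Set $\psi_a=\alpha$ and $\psi_b=-\beta$. For the other vertices of $L^\circ$, set
\[
\psi_v=2\eta\ \text{ for colour }1,\qquad\psi_v=-\eta\ \text{ for colour }2,\qquad\psi_v=0\ \text{ for colours }3,4.
\]
Then $\psi_v\psi_w\le0$ on every edge $vw$ of $L^\circ$. For small $\eta$, we also have $\psi_x+\psi_z\ne0$ on every diagonal $xz$.

\step{2}{The hyperbolic polyhedron}
For an edge $vw$ of $L^\circ$, define $\delta_{vw}\in[0,\pi/2)$ by
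\[\sin\delta_{vw}=-\sin\psi_v\sin\psi_w.\]
We have $\delta_{vw}\le|\psi_v|$, with strict inequality if $\psi_v\ne0$. In particular, $\delta_{vw}\le2\eta$ on every edge except $ab$. For a hole $(x,y,z,w)$ with diagonal $xz$, define
\[
\varphi_{xz}=\max(\delta_{xy}+\delta_{yz},\ \delta_{xw}+\delta_{wz})+\varepsilon.
\]
We claim that the maximum is less than $|\psi_x+\psi_z|$. If $\psi_x\psi_z\ge0$, this follows from the bound on $\delta$. If $\psi_x\psi_z<0$, then $y$ and $w$ have colour $3$ or $4$, and the maximum is zero. By compactness of $R$, for small $\varepsilon$ we get
\begin{equation}\label{eq:phi}
0<\varphi_{xz}<|\psi_x+\psi_z|.
\end{equation}
Moreover, $\varphi_{xz}\le\delta_{ab}+5\eta$ for the holes containing $ab$, and $\varphi_{xz}\le5\eta$ for the others. We require that $\delta_{ab}+10\eta<\pi/2$ on $R$.

Give each edge $vw$ of $L^\circ$ the angle $\pi/2-\delta_{vw}$, and each diagonal $xz$ the angle $\varphi_{xz}$. We check the hypotheses of Theorem~\ref{teo:andreev}.
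\begin{enumerate}
\item A face inside a hole has angle sum at least $\pi+\varepsilon$. Any other face has angle sum at least $3\pi/2-\delta_{ab}-4\eta>\pi$.
\item By (T1), a $3$-cycle that bounds no face contains two diagonals. They share a vertex, so at most one of them lies in a hole containing $ab$. The angle sum is at most $(\delta_{ab}+5\eta)+5\eta+\pi/2<\pi$.
\item The diagonals have angles less than $\pi/2$, so this follows from (T2).
\end{enumerate}
We obtain a compact polyhedron with normals $n_v$, whose Gram matrix depends continuously on $(\alpha,\beta)\in R$.

\step{3}{Tilting}
Write $\R^{3,2}=\R^{3,1}\oplus\R\tau$ with $\pr{\tau,\tau}=-1$, and set
\[
e_v=\frac{n_v+(\sin\psi_v)\tau}{\cos\psi_v},\qquad\text{so that}\qquad-\pr{e_v,e_w}=\frac{-\pr{n_v,n_w}+\sin\psi_v\sin\psi_w}{\cos\psi_v\cos\psi_w}.
\]
These are unit vectors. On an edge of $L^\circ$ we have $-\pr{n_v,n_w}=\sin\delta_{vw}$, so $\pr{e_v,e_w}=0$. For any other pair,
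\[
\pr{e_v,e_w}<-1\iff-\pr{n_v,n_w}>\cos(\psi_v+\psi_w).
\]
This holds for the diagonals by \eqref{eq:phi}. It holds for pairs that are not adjacent in $T$ because then $-\pr{n_v,n_w}>1$. So the $e_v$ form a realization of $L^\circ$.

\step{4}{Prescribing the widths}
Put $\sigma=\tan\alpha\cos\beta$. We take $R$ to be a rectangle $[\sigma_-,\sigma_+]\times[\beta_-,\beta_+]$ in the coordinates $(\sigma,\beta)$, with $0<\sigma_-<\sqrt{s^2-1}<\sigma_+$.

We have $\psi_c=O(\eta)$ and $\varphi_{ac}=\delta_{ab}+O(\eta)$. So, uniformly on $R$, the first width is
\[
-\pr{e_a,e_c}=\frac{\sqrt{1-\sin^2\alpha\sin^2\beta}}{\cos\alpha}+O(\eta)=\sqrt{1+\sigma^2}+O(\eta).
\]
For small $\eta$, it is less than $s$ on the side $\sigma=\sigma_-$ and greater than $s$ on the side $\sigma=\sigma_+$.

Since $d$ is adjacent to $a$, we have $\psi_d\in\{0,-\eta\}$. The second width therefore satisfies
\[
\frac1{\cos\beta}<-\pr{e_b,e_d}\le\frac{-\pr{n_b,n_d}+\eta}{\cos\beta\cos\eta}.
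\]
Choose $\beta_+$ with $1/\cos\beta_+>t$. Then the second width is greater than $t$ on the side $\beta=\beta_+$. On the side $\beta=\beta_-$, all the $\delta_{vw}$ and $\varphi_{xz}$ are at most $2\beta_-$ as soon as $5\eta\le\beta_-$. By Lemma~\ref{lem:pinch}, we can choose $\beta_-$ so small that this forces $-\pr{n_b,n_d}<\sqrt t$, and so that $1/\cos\beta_-<t^{1/4}$. The second width is then less than $t$ on that side, for small $\eta$.

Having fixed $R$, we choose $\eta$ and then $\varepsilon$. The Poincar\'e--Miranda theorem gives a point of $R$ at which the widths are exactly $(s,t)$.

\step{5}{Filling the holes}
We add the vertices of degree $4$ one at a time. Let $v$ be the next one, with link $Q$, and let $G_1$ be the subgraph realized so far. The graph $G_2=Q\cup\{v\}$ is realized by taking $e_v$ orthogonal to the vectors of $Q$.

By Lemma~\ref{lem:comb}(2), no vertex of $G_1$ is adjacent to all of $Q$. The graph $L\setminus(Q\cup\{v\})$ is connected. It stays connected when other vertices of degree $4$ are removed, because their links meet $Q$ in at most an edge, so paths can be rerouted along these links. Hence $G_1\setminus Q$ is connected, and Lemma~\ref{lem:glue} extends the realization to $v$. The widths are unchanged. \qed

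\section{The general case}\label{sec:end}

\begin{lem}\label{lem:prism}
The conclusion of Proposition~\ref{pro:prime} also holds when $L$ is the suspension of an $m$-gon with $m\ge5$.
\end{lem}
\begin{proof}
Write $\R^{3,2}=\R^{1,1}\oplus\R^{2,1}$. Represent the two poles by unit vectors of $\R^{1,1}$, whose product can be any number less than $-1$. Represent the other vertices by the outward normals of a compact right-angled $m$-gon in $\hyp^2$. The remaining width is the hyperbolic cosine of the length of one side. A right-angled pentagon can have a side of any length. The same holds for larger $m$, by gluing pentagons along sides disjoint from that one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:A}]
By Proposition~\ref{pro:real}, it suffices to realize $L$. We argue by induction on the number of vertices.

\step{1}{The initial cases}
Suppose that every square of $L$ is the link of a vertex. If $L$ is a suspension, use Lemma~\ref{lem:prism}. If $L$ is prime and has a vertex of degree $4$, use Proposition~\ref{pro:prime}. Otherwise $L$ has no squares, and Theorem~\ref{teo:andreev} with right angles gives a realization in $\R^{3,1}$.

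\step{2}{Cutting}
Suppose now that some square is not a link. Such a square cuts $L$ into two discs, each with at least two interior vertices. Among all these squares and discs, choose a square $Q=(a,b,c,d)$ and a disc $D_2$ with the fewest interior vertices. Let $D_1$ be the other disc. Let $L_i$ be obtained from $D_i$ by coning off $Q$ with a new vertex $v_i$. Each $L_i$ is a flag triangulation with fewer vertices than $L$. It has at least seven vertices, so it is not the octahedron.

We claim that $L_2$ is prime or a suspension. Let $Q'$ be a square of $L_2$ that is not a link. If $Q'$ avoided $v_2$, it would be a square of $L$ bounding a disc with at least two, but fewer, interior vertices than $D_2$. This contradicts minimality. So, after relabelling, $Q'=(v_2,a,y,c)$ with $y$ interior to $D_2$.

The path $a,y,c$ cuts $D_2$ into two discs, bounded by $(a,b,c,y)$ and $(a,d,c,y)$. Each of these cycles either has a chord through $y$, in which case its disc consists of two faces, or is a square. In the latter case its disc has exactly one interior vertex, by minimality. In all cases, every vertex of $L_2$ other than $a$ and $c$ is adjacent to both of them. So $L_2$ is a suspension, and the claim follows.

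\step{3}{Gluing}
By induction, $L_1$ has a realization. Let $(s,t)$ be its widths at $Q$. By Proposition~\ref{pro:prime} or Lemma~\ref{lem:prism}, $L_2$ has a realization with the same widths at $Q$, which is the link of $v_2$.

Restrict these realizations to $D_1$ and $D_2$. Since $Q$ has no chord, the interior vertices of each $D_i$ span a connected graph. None of them is adjacent to all of $Q$, since by flagness it would then be the only interior vertex. Lemma~\ref{lem:glue} gives a realization of $L$.
\end{proof}

\begin{thebibliography}{BBD+12}

\bibitem[ABBZ12]{abbz} L.~Andersson, T.~Barbot, F.~B\'eguin and A.~Zeghib, \emph{Cosmological time versus CMC time in spacetimes of constant curvature}, Asian J. Math. 16 (2012).

\bibitem[AFW15]{afw} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem[And70]{and} E.~M.~Andreev, \emph{Convex polyhedra in Loba\v cevski\u\i\ spaces}, Mat. Sb. 81 (1970).

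\bibitem[Bar05]{barflat} T.~Barbot, \emph{Globally hyperbolic flat space-times}, J. Geom. Phys. 53 (2005).

\bibitem[Bar15]{bar} T.~Barbot, \emph{Deformations of Fuchsian AdS representations are quasi-Fuchsian}, J. Differential Geom. 101 (2015).

\bibitem[BBD+12]{open} T.~Barbot, F.~Bonsante, J.~Danciger, W.~Goldman, F.~Gu\'eritaud, F.~Kassel, K.~Krasnov, J.-M.~Schlenker and A.~Zeghib, \emph{Some open questions on anti-de Sitter geometry}, arXiv:1205.6103.

\bibitem[BDL18]{bdl} S.~Ballas, J.~Danciger and G.-S.~Lee, \emph{Convex projective structures on nonhyperbolic three-manifolds}, Geom. Topol. 22 (2018).

\bibitem[Ben06]{ben} Y.~Benoist, \emph{Convexes divisibles IV}, Invent. Math. 164 (2006).

\bibitem[BHR24]{bhr} A.~Bobenko, T.~Hoffmann and T.~R\"orig, \emph{Orthogonal ring patterns in the plane}, Geom. Dedicata 218 (2024).

\bibitem[BK25]{bk} J.~Beyrer and F.~Kassel, \emph{$\hyp^{p,q}$-convex cocompactness and higher higher Teichm\"uller spaces}, Geom. Funct. Anal. 35 (2025).

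\bibitem[BM12]{bm} T.~Barbot and Q.~M\'erigot, \emph{Anosov AdS representations are quasi-Fuchsian}, Groups Geom. Dyn. 6 (2012).

\bibitem[Dav08]{dav} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[DO01]{do} M.~Davis and B.~Okun, \emph{Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups}, Geom. Topol. 5 (2001).

\bibitem[HP15]{hp} M.~Hagen and P.~Przytycki, \emph{Cocompactly cubulated graph manifolds}, Israel J. Math. 207 (2015).

\bibitem[Kap94]{kap} M.~Kapovich, \emph{Deformations of representations of discrete subgroups of $\mathrm{SO}(3,1)$}, Math. Ann. 299 (1994).

\bibitem[KL98]{kl} M.~Kapovich and B.~Leeb, \emph{3-manifold groups and nonpositive curvature}, Geom. Funct. Anal. 8 (1998).

\bibitem[Kra09]{kra} D.~Krammer, \emph{The conjugacy problem for Coxeter groups}, Groups Geom. Dyn. 3 (2009).

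\bibitem[LM19]{lm} G.-S.~Lee and L.~Marquis, \emph{Anti-de Sitter strictly GHC-regular groups which are not lattices}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem[Mes07]{mes} G.~Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).

\bibitem[MRT26]{mrt} A.~Moriani, N.~Rungi and E.~Trebeschi, \emph{Ricci curvature of maximal submanifolds in pseudo-hyperbolic spaces and of hyperbolic affine hyperspheres in affine spaces}, arXiv:2612.23212.

\bibitem[MST23]{mst} D.~Monclair, J.-M.~Schlenker and N.~Tholozan, \emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, arXiv preprint, 2023.

\bibitem[RHD07]{rhd} R.~Roeder, J.~Hubbard and W.~Dunbar, \emph{Andreev's theorem on hyperbolic polyhedra}, Ann. Inst. Fourier 57 (2007).

\bibitem[RSST97]{rsst} N.~Robertson, D.~Sanders, P.~Seymour and R.~Thomas, \emph{The four-colour theorem}, J. Combin. Theory Ser. B 70 (1997).

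\bibitem[Sca99]{sca} K.~Scannell, \emph{Flat conformal structures and the classification of de Sitter manifolds}, Comm. Anal. Geom. 7 (1999).

\bibitem[SST23]{sst} A.~Seppi, G.~Smith and J.~Toulisse, \emph{On complete maximal submanifolds in pseudo-hyperbolic space}, arXiv preprint, 2023.

\bibitem[Tre23]{tre} E.~Trebeschi, \emph{Constant mean curvature hypersurfaces in Anti-de Sitter space}, arXiv:2308.12167.

\bibitem[Vin71]{vin71} E.~B.~Vinberg, \emph{Discrete linear groups generated by reflections}, Math. USSR Izv. 5 (1971).

\bibitem[Vin85]{vin85} E.~B.~Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys 40 (1985).

\end{thebibliography}

\end{document}
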